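# The lifting problem for finite group actions on Kirchberg algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the finite groups $G$ for which every action of $G$ on the K-theory of a UCT Kirchberg algebra lifts to an action on the algebra. They are the groups in which each Sylow subgroup is either cyclic, or isomorphic to $C_p\times C_p$ with its normalizer acting through $SL_2(\mathbb F_p)$.

## 1. Introduction

Kirchberg algebras are assumed to satisfy the UCT. The invariant $K_*(A)$ includes the class of the unit when $A$ is unital. By the Kirchberg–Phillips theorem [Ph], every isomorphism of invariants comes from an isomorphism of algebras. Say that $G$ has the **lifting property** if, for every Kirchberg algebra $A$, every homomorphism $G\to\operatorname{Aut}K_*(A)$ lifts to a homomorphism $G\to\operatorname{Aut}A$.

**Previous results.**

- Benson, Kumjian and Phillips [BKP] lifted actions of $C_2$ when $[1_A]=0$.
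- Spielberg used his graph-based models [S1] to prove the lifting property for groups of prime order [S2].
- Katsura [K1] proved it for finite groups with cyclic Sylow subgroups. To my knowledge this is the best previous result. He posed the general *Lifting Problem*, and the *Splitting Problem* for $\operatorname{Aut}A\to\operatorname{Aut}K_*(A)$.
- Treumann [Tr] adapted Carlsson's counterexample [Ca] to Steenrod's Moore space problem. He found a module over an elementary abelian $2$-group that is not the homotopy of an even $KU$-module with group action. He left open whether such a module exists for $C_2\times C_2$.

We solve the problem for all finite groups.

**Theorem.** *For a finite group $G$ the following are equivalent.*

*(a) $G$ has the lifting property.*

*(b) Every countable $\mathbb ZG$-module is $K_0(A)$ for some separable $G$-$C^*$-algebra $A$ with $K_1(A)=0$.*

*(c) Every countable $\mathbb ZG$-module is $\pi_0X$ for some $KU$-module $X$ with $G$-action and $\pi_1X=0$.*

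*(d) For every prime $p$, a Sylow $p$-subgroup $P$ is cyclic, or $P\cong C_p\times C_p$ and $N_G(P)$ acts on $P$ with determinant $1$.*

For example, $C_p\times C_p$, $A_4$, $A_5$, and $PSL_2(\ell)$ for primes $\ell\equiv\pm3\pmod 8$ have the lifting property. The groups $Q_8$, $D_8$, $C_p\times C_{p^2}$, $C_p^3$, $S_4$ and $C_3\times S_3$ do not. The proof also gives the following.

**Corollary.**

1. *Let $A$ be the stable Kirchberg algebra with $K_0=\mathbb Z^4$ and $K_1=0$. The action of $Q_8$ on the Hurwitz quaternions does not lift to $A$. So $\operatorname{Aut}A\to GL_4(\mathbb Z)$ does not split.*
2. *Every module over $C_p\times C_p$ is the homotopy of an even $KU$-module with group action. For $p=2$ this answers Treumann's question.*
3. *If $G$ fails (d), there is a simple unital AF algebra with an action of $G$ on its scaled dimension group that does not lift.*

Katsura's proof uses resolutions of length one by permutation modules. These exist for all modules only when the Sylow subgroups are cyclic [K2]. For $C_p\times C_p$ we find another finite family of lattices that resolves every module in one step (§4). We realize this family, with all its morphisms, using the $p$ twisted forms of K-theory (§3). The determinant condition says that the twists are invariant under conjugation. Necessity is proved in §6. As in [Ca], most of the test modules are built from cones on cohomology classes.

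## 2. Lifts

### 2.1. Notation

Let $ku$ be connective K-theory, with Bott class $\beta$, so that $ku/\beta=H\mathbb Z$. We work in $\operatorname{Fun}(BG,\operatorname{Mod}_{ku})$. For an object $X$, the quotient $X/\beta$ lies in the derived category of $\mathbb ZG$. Call $X$ *finite* if its underlying $ku$-module is perfect.

A **lift** of a $\mathbb ZG$-module $M$ is an object $X$ with $\pi_*X=M[\beta]$. Inverting $\beta$ and taking connective covers shows that (c) says exactly that every countable module has a lift.

Using the Tate construction, put $k_G^n(X)=\pi_{-n}X^{tG}$. If $X$ is connective and $n\ge1$, this is $\pi_{-n}X^{hG}$. There is an exact sequence
$$k_G^{n+2}(X)\xrightarrow{\beta}k_G^n(X)\xrightarrow{\rho}\hat H^n(G;X/\beta)\xrightarrow{\partial}k_G^{n+3}(X).$$
The operator $d=\rho\partial$ is the first Atiyah–Hirzebruch differential. It commutes with restriction and satisfies the Leibniz rule for tensor products.

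If $X$ is finite and $n$ is large, $k_G^n(X)$ is the inverse limit of the finite groups $k_G^n(X/\beta^r)$. Hence, for finite $X$ and any $n$,
$$\rho=0\text{ in degrees }n,n+2,n+4,\dots\quad\Longrightarrow\quad k_G^n(X)=0.\tag{1}$$

A *lattice* is a finitely generated $\mathbb Z$-free module. For lifts $X,Y$ of lattices $M,N$, put $\operatorname{Ext}_G^n(X,Y)=k_G^n(X^\vee\otimes Y)$. The exact sequence for homotopy fixed points gives:

- If $\operatorname{Ext}^3_G(X,Y)=0$, every homomorphism $M\to N$ lifts to a map $X\to Y$.
- If $\operatorname{Ext}^4_G(X,Y)=0$, every extension $0\to N\to M'\to M\to0$ lifts to a cofibre sequence $Y\to X'\to X$.

Lattices are *stably isomorphic* if they become isomorphic after adding projectives. Write $\mathbb Z\langle n\rangle$ for any iterated syzygy or cosyzygy lattice $\Omega^{-n}\mathbb Z$. Thus $\hat H^i(G;\mathbb Z\langle n\rangle)=\hat H^{i+n}(G;\mathbb Z)$.

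A lift $X$ of $\mathbb Z$ gives a lift $X\langle n\rangle$ of $\mathbb Z\langle n\rangle$, by taking fibres of maps from free modules $ku[G]^r$, or dually. It agrees with $\Sigma^nX$ up to finitely many free cells, which Tate groups do not see. Standard facts on group cohomology can be found in [Br].

### 2.2. Passing to $C^*$-algebras

We use three results.

- $KK^G$ is the homotopy category of a stable $\infty$-category with countable colimits. By its universal property, K-theory is an exact functor $K$ from it to $\operatorname{Fun}(BG,\operatorname{Mod}_{KU})$. This functor preserves countable sums [BEL, §1.1].
- Every object of the localizing subcategory generated by $\mathbb C$ and $C(G)$ is $KK^G$-equivalent to an action on a separable type I algebra [DEM, Theorem 3.10].
- Every action on a separable nuclear algebra is $KK^G$-equivalent to an outer action on a stable, separable, nuclear, simple, purely infinite algebra [Me, Theorem 2.1].

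The first gives (b)⇒(c). The implication (a)⇒(b) holds because every pair of countable abelian groups is the K-theory of a stable Kirchberg algebra.

**Proposition 2.1.** *Suppose that every countable $\mathbb ZG$-module $M$, with any given $m\in M^G$, has a lift $X$ and an equivariant map $ku\to X$ representing $m$. Then $G$ has the lifting property.*

*Proof.* Let $M_0,M_1$ be countable modules and $m\in M_0^G$. The hypothesis gives a $KU$-module $X$ with $G$-action and $\pi_iX=M_i$, and an equivariant map $KU\to X$ representing $m$.

We have $K(C(G))=KU[G]$ and $KK_*^G(C(G),A)=K_*(A)$. Let $A_0$ be the sum of $\mathbb C$ and countably many copies of $C(G)$ and its suspension. Extend $KU\to X$ to a map $K(A_0)\to X$ that is onto on homotopy.

Given $K(A_n)\to X$, map a countable sum of copies of $C(G)$ and its suspension to $A_n$, with image in K-theory equal to the kernel of $K_*(A_n)\to\pi_*X$. Let $A_{n+1}$ be the cofibre. A map out of a free module that vanishes on homotopy is null, so the map to $X$ extends to $K(A_{n+1})$.

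The colimit $A$ satisfies $K(A)\simeq X$, and $m$ comes from $KK^G(\mathbb C,A)$. By the other two quoted results, we may replace $A$ by a stable Kirchberg algebra $B$ with an outer action.

The crossed product $B\rtimes G$ is simple and purely infinite [KK, Lemma 10], and $B^G$ is a full corner of it. So every class in $KK^G(\mathbb C,B)=K_0(B^G)$ is represented by a nonzero invariant projection $e$. For suitable $e$, the algebra $eBe$ realizes $(M_0,m,M_1)$. The Kirchberg–Phillips theorem transports these actions to any stable or unital Kirchberg algebra with the given invariant. ∎

## 3. Twists and strings

In §§3–4, $E=C_p\times C_p$. Put $R=\mathbb F_p[a,b]$ with $|a|=|b|=2$. Then
$$H^{>0}(E;\mathbb Z)=R_+\oplus Rc,\qquad |c|=3,$$
and $\hat H^{\pm1}(E;\mathbb Z)=0$. Multiplication by $c$, from $\hat H^n$ to $\hat H^{n+3}$, is onto for $n=0$ and bijective for even $n\ge2$. By Tate duality it is injective for odd $n\le-3$.

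Put $q=a^pb-ab^p$, a product of $p+1$ distinct linear forms. Pullback by an automorphism of $E$ multiplies both $c$ and $q$ by its determinant.

### 3.1. An Euler characteristic

In the Atiyah–Hirzebruch spectral sequence for $ku^*(BE)$, the Chern classes $a,b$ survive. Up to a unit, the first nonzero differential is $\beta^{p-1}\delta P^1$. Here $\delta$ is the integral Bockstein, and $P^1=Sq^2$ if $p=2$. This differential sends $c$ to a unit times $\beta^{p-1}q$.

So $\mathcal R=ku^*(BE)$ is even, and in positive filtration its associated graded is $R[\beta]/(\beta^{p-1}q)$. In particular $q$ has a lift $\tilde q\in\mathcal R$ with
$$\beta^{p-1}\tilde q=0.\tag{2}$$

Let $\mathfrak q\ne R_+$ be a homogeneous prime of $R$. A subscript $\mathfrak q$ means that we invert the homogeneous elements of $\mathcal R$ whose image in $R$ is outside $\mathfrak q$. The ring $\mathcal R_{\mathfrak q}$ is graded local, with $\mathcal R_{\mathfrak q}/\beta=R_{\mathfrak q}$. Localization depends only on large degrees, so it does not distinguish Tate cohomology from ordinary cohomology.

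For finite $X$, the module $k_E^*(X)_{\mathfrak q}$ is finitely generated. Indeed, $\pi_*X^{hE}$ is $\beta$-adically complete, and modulo $\beta$ it embeds in the Noetherian module $H^*(E;X/\beta)$.

Localization at $\mathfrak q=0$ is called *generic*. By (2), $k_E^*(X)_{(0)}$ has finite length. Define
$$\chi(X)=\operatorname{length}k_E^{\rm ev}(X)_{(0)}-\operatorname{length}k_E^{\rm odd}(X)_{(0)}.$$
This is additive in cofibre sequences.

**Lemma 3.1.** *Let $X$ be finite, and suppose $d:\hat H^{\rm ev}(E;X/\beta)_{\mathfrak q}\to\hat H^{\rm odd}(E;X/\beta)_{\mathfrak q}$ is bijective. Then $k_E^{\rm ev}(X)_{\mathfrak q}=0$ and $k_E^{\rm odd}(X)_{\mathfrak q}\cong\hat H^{\rm odd}(E;X/\beta)_{\mathfrak q}$.*

*Proof.* Localize throughout. Since $d\rho=0$, we get $k^{\rm ev}=\beta k^{\rm ev}$. Since $\rho\partial$ is onto, $k^{\rm odd}=\operatorname{im}\partial+\beta k^{\rm odd}$, so $\beta k^{\rm odd}=\beta^2k^{\rm odd}$. Apply Nakayama's lemma. ∎

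For $\tau\in H^3(E;\mathbb Z)=\mathbb F_pc$, let $\mathbf 1_\tau$ be the lift of $\mathbb Z$ classified by
$$BE\xrightarrow{\tau}K(\mathbb Z,3)\to BGL_1(ku).$$
Then $\mathbf 1_\sigma\otimes\mathbf 1_\tau=\mathbf 1_{\sigma+\tau}$. With a suitable sign convention, tensoring with $\mathbf 1_\tau$ changes $d$ to $d+\tau$ [AS].

For $\tau\ne0$, the differential of $\mathbf 1_\tau$ is therefore bijective from $H^n$ to $H^{n+3}$ for even $n\geq2$. By (1), Lemma 3.1 and the computation of $\mathcal R$,
$$k_E^n(\mathbf 1_\tau)=0\ \ (n\ge2\text{ even}),\qquad \chi(\mathbf 1_\tau)=-1,\qquad\chi(\mathbf 1_0)=p-1.\tag{3}$$

### 3.2. Strings

A **string** of length $j$ is a filtered $E$-lattice with two properties.

- Its successive quotients, called *cells*, are $\mathbb Z\langle m\rangle,\mathbb Z\langle m+2\rangle,\dots,\mathbb Z\langle m'\rangle$, listed from the top quotient to the bottom submodule. Here $m$ is even and $m'=m+2j-2$.
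- Any two consecutive cells form a nonsplit extension. Its class is thus a nonzero multiple of $c$.

The dual of a string is a string with top degree $-m'$ and bottom degree $-m$. On a subgroup of order $p$, a string is stably isomorphic to $\mathbb Z^j$, because cyclic groups have no odd integral cohomology.

**Lemma 3.2.** *Let $M$ be a string.*

*(i) If $n$ is odd and $n+m'\ge-1$, projection to the top cell embeds $\hat H^n(E;M)$ in $\hat H^{n+m}(E;\mathbb Z)$. The image is zero if $n+m<3$.*

*(ii) The generic rank of $\hat H^*(E;M)$ is at most one in each parity.*

*Proof.* In the spectral sequence of the filtration, the first differential goes from each cell to the next lower one, and is a nonzero multiple of $c$.

An odd class of positive degree on a cell other than the top one is a boundary. A nonzero odd class of negative degree on a cell other than the bottom one is not a cycle. The hypothesis of (i) excludes negative odd classes on the bottom cell. This proves (i).

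Generically, $c$ maps even classes isomorphically onto odd classes. So only the odd part of the top cell and the even part of the bottom cell can survive. ∎

**Lemma 3.3.** *Assign distinct twists to the cells of a string of length at most $p$. Then the string has a filtered lift in which the cell of degree $n$ and twist $\tau$ lifts to $\mathbf 1_\tau\langle n\rangle$.*

*Proof.* Add cells from the bottom up. For $n<n'$ and $\sigma\ne\tau$, (3) gives
$$\operatorname{Ext}^4_E(\mathbf 1_\tau\langle n\rangle,\mathbf 1_\sigma\langle n'\rangle)=k_E^{4+n'-n}(\mathbf 1_{\sigma-\tau})=0.$$
So each obstruction group vanishes. ∎

We call these objects *lifted strings*.

**Lemma 3.4.** *Let $Y$ be a lifted string of length $j\le p-1$ and bottom degree $m'$, one of whose twists is $0$. Then $k_E^n(Y)=0$ for odd $n$ with $n+m'\ge-1$.*

*Proof.* Let $L=k_E^*(Y)_{(0)}$. The kernel and cokernel of $\beta$ on $L$ have equal length. By Lemma 3.2(ii) these lengths sum to at most two. So $L$ is cyclic, and is concentrated in one parity. By (3), $\chi(Y)=p-j>0$, so $L$ is even.

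Every odd class of $k_E^*(Y)$ therefore reduces to an $R$-torsion class in $\hat H^*(E;Y/\beta)$. In the stated range the odd cohomology is $R$-torsion-free, by Lemma 3.2(i). Now apply (1). ∎

Call a lifted string *standard* if it has top degree $0$ or $2$, length $j\le p-1$, and twists $0,c,\dots,(j-1)c$. For example, $ku$ is standard. Automorphisms of $E$ of determinant one preserve the class of standard strings.

**Proposition 3.5.** *If $X$ and $Y$ are standard, then $\operatorname{Ext}^3_E(X,Y)=0$.*

*Proof.* Let their lengths be $i$ and $j$.

Suppose $i\le j$. A cell $\mathbf 1_\tau\langle n\rangle$ of $X$ has $n\le2i$, and $\tau$ occurs in $Y$. The bottom degree of $Y$ is at least $2j-2$. So $k_E^{3-n}(Y\otimes\mathbf 1_{-\tau})=0$ by Lemma 3.4, and the claim follows by filtering $X$.

Suppose $i>j$. A cell $\mathbf 1_\tau\langle n\rangle$ of $Y$ has $n\ge0$, and $\tau$ occurs in $X$. The bottom degree of $X^\vee$ is at least $-2$. So $k_E^{3+n}(X^\vee\otimes\mathbf 1_\tau)=0$, and the claim follows by filtering $Y$. ∎

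## 4. Resolutions over $\mathbb Z[C_p\times C_p]$

For a set $\mathcal U$ of lattices, $\operatorname{Add}\mathcal U$ consists of the summands of direct sums of its members. A **$\mathcal U$-resolution** of $M$ is an exact sequence $0\to F_1\to F_0\to M\to0$, with $F_i\in\operatorname{Add}\mathcal U$, such that every map from a member of $\mathcal U$ to $M$ lifts to $F_0$.

**Theorem 4.1.** *There is a finite set $\mathcal U$ of $E$-lattices such that every $\mathbb ZE$-module has a $\mathcal U$-resolution. It consists of all the $\mathbb Z[E/H]$ and some strings of top degree $0$ or $2$ and length at most $p-1$. The class $\operatorname{Add}\mathcal U$ is invariant under $\operatorname{Aut}E$.*

We first bound the global dimension of the endomorphism ring of a family of ideals. This method goes back to Auslander; compare [Iy].

### 4.1. Ideals

Let $\Lambda=\mathbb ZE$, and let $\bar\Lambda$ be its quotient by the norm element. Let $Z_0,\dots,Z_p$ be the subgroups of order $p$. Characters with these kernels embed $\bar\Lambda$ in $O=\prod_iO_i$, where $O_i=\mathbb Z[\xi]$ and $\xi$ is a primitive $p$th root of unity. Let $e_i$ be the unit of $O_i$.

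Identify the augmentation ideal $I$ with its image in $\bar\Lambda$. For $n\in\mathbb Z$ put $\mathfrak c_n=(IO)^n$. The *symbol* of an element of $\mathfrak c_n\setminus\mathfrak c_{n+1}$ is its class in $\mathfrak c_n/\mathfrak c_{n+1}\cong\mathbb F_p^{p+1}$.

Put $x=s-1$ and $y=t-1$ for generators $s,t$ of $E$. Let $\mathrm{Sym}^n$ be the space of forms of degree $n$ in $\mathbb F_p[x,y]$, with $\mathrm{Sym}^n=0$ for $n<0$. For $n\ge1$ the composite
$$\mathrm{Sym}^n\twoheadrightarrow I^n/I^{n+1}\to\mathfrak c_n/\mathfrak c_{n+1}$$
is evaluation at the points of $\mathbb P^1(\mathbb F_p)$. It is injective for $n\le p$ and surjective for $n\ge p$.

Thus $I^n/I^{n+1}=\mathrm{Sym}^n$ for $1\le n\le p$. The ideal $I^p$ has $p$-power index in $O$, so it contains some $\mathfrak c_n$, and surjectivity gives $I^p=\mathfrak c_p$. Consequently $I^{p-1}$ has index $p$ in $\mathfrak c_{p-1}=pO$. As $\bar\Lambda/I=\mathbb Z/p^2$, we get $\mathfrak c_{p-1}=I^{p-1}+\mathbb Zp\subset\bar\Lambda$.

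Put $J(r,s)=I^r+\mathfrak c_s$, where $I^r=\bar\Lambda$ for $r\le0$. We assume $r\le s\le p$, and $r\ge1$ if $s=p$. In a degree $n<s$, the symbols of $J(r,s)$ span $\mathrm{Sym}^n$ if $n\ge r$, and there are none otherwise. For $s\ge1$ we claim that
$$\{w\in\mathbb Q\otimes O: wI\subset J(r,s)\}=J(r-1,s-1).\tag{4}$$

The inclusion $\supset$ is clear. Let $w$ belong to the left side, with symbol $\bar w$ of degree $n<s-1$. Then $n+1\ge r$, and $x\bar w=f$, $y\bar w=g$ for some $f,g\in\mathrm{Sym}^{n+1}$. Since $n+2\le p$, the equality $yf=xg$ holds as an identity of forms. Hence $\bar w\in\mathrm{Sym}^n$. Subtract an element of $I^n$ with this symbol and repeat. This proves (4).

Define
$$U_j=I^j=J(j,p)\quad(1\le j\le p),\qquad V_j=J(j,p-1)\quad(0\le j\le p-1),$$
$$\mathcal T=\{U_1,\dots,U_{p-1},\ V_0,\dots,V_{p-2},\ O_0,\dots,O_p\}.$$

**Lemma 4.2.** *Every $\mathbb Z$-free $\bar\Lambda$-module has a $\mathcal T$-resolution.*

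*Proof.* A nonzero form of degree less than $p$ cannot vanish at $p$ points. So the largest $O$-submodules of $U_j$ and $V_j$ are $\mathfrak c_p$ and $\mathfrak c_{p-1}$. Together with (4), this gives the following for sources in $\mathcal T$:
$$\begin{aligned}
\operatorname{Hom}(U_k,U_j)&=J(j-k,\ p-k),\\
\operatorname{Hom}(V_k,U_j)&=J(\max(j-k,1),\ p-k),\\
\operatorname{Hom}(U_k,V_j)=\operatorname{Hom}(V_k,V_j)&=J(j-k,\ p-1-k),\\
\operatorname{Hom}(O_i,U_j)=\mathfrak c_pe_i,\qquad&\operatorname{Hom}(O_i,V_j)=\mathfrak c_{p-1}e_i.
\end{aligned}$$

Let $T$ be the sum of the members of $\mathcal T$, and $\Gamma=\operatorname{End}(T)$. View $\Gamma$-modules as contravariant functors on $\mathcal T$. We show that $\operatorname{gldim}\Gamma\le3$.

As $\Gamma$ is a $\mathbb Z$-order, it suffices to treat simple modules. The ring $\Gamma[1/p]$ is Morita equivalent to $O[1/p]$, so only simple modules of characteristic $p$ matter. Each $W\in\mathcal T$ has local $p$-adic endomorphism ring with residue field $\mathbb F_p$. So these simple modules are the unique simple quotients $\sigma(W)$ of the functors $\operatorname{Hom}(-,W)/p$.

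Since $U_p\cong V_{p-1}\cong O$, the following functors have projective dimension at most one:
$$Q_j=\frac{\operatorname{Hom}(-,V_j)}{\operatorname{Hom}(-,V_{j+1})},\qquad Q'_j=\frac{\operatorname{Hom}(-,U_j)}{\operatorname{Hom}(-,U_{j+1})},\qquad D_i=\frac{\operatorname{Hom}(-,\mathfrak c_{p-1}e_i)}{\operatorname{Hom}(-,\mathfrak c_pe_i)}.$$
Here $0\le j\le p-2$ for $Q_j$, and $1\le j\le p-1$ for $Q'_j$. Put $Q_{-1}=Q'_0=0$.

Both $Q_j$ and $Q'_j$ vanish on each $O_i$. They take the value $\mathrm{Sym}^{j-k}$ on $U_k$ and $V_k$, except that $Q'_j(V_j)=0$. The functor $D_i$ takes the value $\mathbb F_p$ on $U_k$, $V_k$ and $O_i$, and vanishes on the other $O_{i'}$.

Evaluation on each object now shows that these sequences are exact:
$$0\to Q'_j\to Q_j\to\sigma(V_j)\to0,$$
$$0\to Q_{j-2}\xrightarrow{(y,-x)}Q_{j-1}^2\xrightarrow{(x,y)}Q'_j\to\sigma(U_j)\to0,$$
$$0\to Q_{p-2}\xrightarrow{\ell_i}Q'_{p-1}\xrightarrow{e_i}D_i\to\sigma(O_i)\to0.$$
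In the last one, $\ell_i=z_i-1$ for a generator $z_i$ of $Z_i$. So $\operatorname{gldim}\Gamma\le3$.

Let $M$ be a $\mathbb Z$-free $\bar\Lambda$-module. The embedding $M\to\operatorname{Hom}_{\mathbb Z}(\bar\Lambda,M)$ splits over $\mathbb Z$. Its target is a sum of copies of $\bar\Lambda^*\cong I=U_1$. Repeating this for the cokernel exhibits $M$ as the kernel of a map in $\operatorname{Add}\mathcal T$.

So $\operatorname{Hom}(T,M)$ is a second syzygy, and has projective dimension at most one. Evaluating a projective resolution at $V_0=\bar\Lambda$ gives a $\mathcal T$-resolution. ∎

### 4.2. From ideals to strings

Let $U$ be a $\mathbb Z$-free $\bar\Lambda$-module. Choose a free abelian group $S$, with trivial action, and a surjection from $S$ to the coinvariants $U_E$. Put
$$\hat U=U\times_{U_E}S.$$
Then $\hat U/\hat U^E=U$ and $\hat U_E=S$. Another choice of $S$ gives the same module after adding $\mathbb Z$-free trivial summands.

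We may take $\hat V_0=\Lambda$ and $\hat O_i=\mathbb Z[E/Z_i]$. For $U_j$ choose $S_j$ with $S_j/p=\mathrm{Sym}^j$. For $j=p$, make the choice so that
$$\hat U_p\cong\textstyle\bigoplus_i\mathbb Z[E/Z_i].\tag{5}$$
For $1\le j\le p-2$ we have $(V_j)_E=V_j/I^{j+1}=\mathrm{Sym}^j\oplus\mathbb F_p$, and we choose $S_j\oplus\mathbb Z$.

**Lemma 4.3.** *For $1\le j\le p$, the lattice $\hat U_j$ is stably a string of top degree $2$ and length $j$. For $1\le j\le p-2$, the lattice $\hat V_j$ is stably a string of top degree $0$ and length $j+1$.*

*Proof.* Put $\hat U_0=\Lambda$ and $S_0=\mathbb Z$. For $0\le j<p$, the composite $\hat U_{j+1}\twoheadrightarrow U_{j+1}\hookrightarrow\hat U_j$ gives an exact sequence
$$0\to S_{j+1}\to\hat U_{j+1}\to\hat U_j\to S_j\to0.$$
Its class $\kappa\in H^2(E;\operatorname{Hom}(S_j,S_{j+1}))$ is the Bockstein of the homomorphism
$$E\to\operatorname{Hom}(\mathrm{Sym}^j,\mathrm{Sym}^{j+1}),\qquad g\mapsto\text{multiplication by }g-1.$$
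Taking $a,b$ dual to $s,t$, we get $\kappa=\pm(ax+by)$. In the derived category, the fibre $F$ of $\hat U_{j+1}\to\hat U_j$ is the cone of $\kappa:S_j[-2]\to S_{j+1}$.

The map $S_{j+1}\to\mathbb Z[2j+2]$ given by $x^ky^l\mapsto b^k(-a)^l$ annihilates $\kappa$, so it extends to $F$. The corresponding sequence
$$0\to R^{j+1}\to R^{j+2}\to(a,b)^{j+1}\to0$$
is exact. So $F\to\mathbb Z[2j+2]$ is an isomorphism on cohomology in large degrees. A lattice over a $p$-group whose cohomology vanishes in large degrees is projective. Hence $F$ is stably $\mathbb Z\langle2j+2\rangle$.

For $j=0$, this says that $\hat U_1$ is stably $\mathbb Z\langle2\rangle$. For $j\ge1$, it makes $\hat U_{j+1}$ stably an extension with quotient $\hat U_j$ and submodule $\mathbb Z\langle2j+2\rangle$.

This extension does not split. Indeed, $\hat H^0(E;\hat U_j)=pS_j/p^2S_j$ has dimension $j+1$. So $\hat H^0(E;\hat U_{j+1})$ has dimension $j+2$, which is already the dimension of $H^{2j+2}(E;\mathbb Z)$. By induction and Lemma 3.2(i), applied to $\hat U_j^*$ in degree $2j+3$, the extension class remains nonzero on the bottom cell of $\hat U_j$. So we obtain a string.

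Finally, there is an exact sequence $0\to\hat U_j\to\hat V_j\to\mathbb Z\to0$. It does not split, because invariant elements of $\hat V_j$ map into $p\mathbb Z$. By Lemma 3.2(i) in degree $1$, its class remains nonzero on the top cell of $\hat U_j$. ∎

### 4.3. Proof of Theorem 4.1

Take $\mathcal U=\{\mathbb Z\}\cup\{\hat W:W\in\mathcal T\}$. The class $\operatorname{Add}\mathcal U$ is invariant under $\operatorname{Aut}E$. Since it contains $\Lambda$, it is unchanged when $\hat U_j,\hat V_j$ are replaced by the strings of Lemma 4.3. It remains to construct resolutions.

First let $M$ be $\mathbb Z$-free, and put $\bar M=M/M^E$. This is a $\bar\Lambda$-module. It is $\mathbb Z$-free because $(x,y)$ embeds it in $M^2$. Since $M^E\cap IM=0$,
$$M=\bar M\times_{\bar M_E}M_E.\tag{6}$$
It follows that every map $U\to\bar M$ lifts to a map $\hat U\to M$.

Take a $\mathcal T$-resolution $0\to T_1\to T_0\to\bar M\to0$. It gives a surjection $F_0=\hat T_0\oplus M^E\to M$.

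Every map $\mathbb Z\to M$ lifts to $F_0$. So does every map $\hat W\to M$ with $W\in\mathcal T$. To see this, lift the induced map $W\to\bar M$ to $T_0$, and then to a map $\hat W\to\hat T_0$. The error takes values in $M^E$.

Let $K$ be the kernel of $F_0\to M$. The snake lemma gives $K/K^E=T_1$. Since $\hat U_1\in\mathcal U$ is stably $\mathbb Z\langle2\rangle$, the map $\hat H^{-2}(E;F_0)\to\hat H^{-2}(E;M)$ is onto. Also $\hat H^{-1}(E;F_0)=0$, because $(F_0)_E$ is torsion-free. Hence $\hat H^{-1}(E;K)=0$.

The norm thus embeds $K_E$ in $K$, so $K_E$ is free. By (6), $K$ is of the form $\hat T_1$, and lies in $\operatorname{Add}\mathcal U$. This gives the resolution of $M$.

Now let $M=F/K$ be arbitrary, with $F$ free. Embed $K$ in the free module $F'=\Lambda\otimes_{\mathbb Z}K$ by the usual $\mathbb Z$-split map. The pushout $M'=(F\oplus F')/K$ is $\mathbb Z$-free, and there is an exact sequence $0\to F'\to M'\to M\to0$.

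We have $\operatorname{Ext}^1_\Lambda(U,F')=0$ for every lattice $U$, so maps $U\to M$ lift to $M'$. A $\mathcal U$-resolution $F_1\to F_0\to M'$ therefore gives a $\mathcal U$-resolution $F_1\oplus F'\to F_0\to M$. ∎

## 5. Proof of (d)⇒(a)

Choose one Sylow subgroup $P$ for each prime dividing $|G|$. If $P$ is noncyclic, let $\mathcal U_P$ be the set in Theorem 4.1.

If $P$ is cyclic, let $\mathcal U_P=\{\mathbb Z[P/H]:H\le P\}$. Every countable $\mathbb ZP$-module has a resolution of length one by permutation modules ([K2], quoted as [K1, Theorem 1.6]). This is a $\mathcal U_P$-resolution, since permutation modules have vanishing $H^1$ on all subgroups.

Lift $\mathbb Z[P/H]$ to $ku[P/H]$, and lift the strings to standard strings. Put
$$\mathcal F=\{\mathbb Z\}\cup\{\operatorname{Ind}_P^GU:U\in\mathcal U_P\},$$
with the lift $ku$ and the induced lifts.

**Every map between members of $\mathcal F$ lifts.** This is clear for maps $\mathbb Z\to\mathbb Z$. In the other cases, the Mackey formula expresses the obstruction group as a sum of groups $\operatorname{Ext}^3_H(X,{}^gY)$ of two kinds.

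- $H$ is cyclic. Then both lattices restrict to summands of permutation modules. Their Hom lattice has no odd cohomology, and (1) applies.
- $H=P$ is noncyclic, $g\in N_G(P)$, and $X,Y$ are standard strings. By (d), ${}^gY$ is standard, and Proposition 3.5 applies.

**Every countable module $M$ has an $\mathcal F$-resolution.** Let $F_0\to M$ be the sum of all maps from members of $\mathcal F$ to $M$. This is a countable sum, and the map is onto. Let $K$ be its kernel.

By the Mackey formula, $F_0|_P\in\operatorname{Add}\mathcal U_P$. By adjunction, every map from a member of $\mathcal U_P$ to $M|_P$ lifts to $F_0$. Compare with a $\mathcal U_P$-resolution $F_1'\to F_0'\to M|_P$. Both projections from $F_0\times_MF_0'$ split, so
$$K|_P\oplus F_0'\cong F_1'\oplus F_0|_P.$$
Thus $K|_P\in\operatorname{Add}\mathcal U_P$. The indices $|G:P|$ have greatest common divisor one, so $K$ is a summand of $\bigoplus_P\operatorname{Ind}_P^G(K|_P)$. Hence $K\in\operatorname{Add}\mathcal F$.

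By the Eilenberg swindle, $K\oplus F\cong F$ for some countable sum $F$ of members of $\mathcal F$. We obtain an exact sequence
$$0\to F\to F_0\oplus F\to M\to0.$$
Each summand of $F$ maps into a finite subsum, so the first map lifts. The cofibre $X$ of the lifted map is a lift of $M$. Each $m\in M^G$ is the image of the generator of a summand $\mathbb Z$ of $F_0$, so it is represented by a map $ku\to X$. Proposition 2.1 gives (a). ∎

For $G=C_p\times C_p$, the construction of $X$ does not need countability. This proves Corollary 2.

## 6. Proof of (c)⇒(d)

### 6.1. A lattice attached to a subgroup of order $p$

Let $Z\le G$ have order $p$. Recall that $\mathcal O=k_Z^0(ku)=\mathbb Z_p[\xi]$. It has uniformizer $\varpi=\xi-1=\beta a$, where the Chern class $a\in k_Z^2(ku)$ is invertible.

Let $X$ lift $M$, and suppose that $\hat H^*(Z;M)$ is concentrated in one parity $\epsilon$. Then the Tate spectral sequence collapses. Consequently $L(X)=k_Z^\epsilon(X)$ is a torsion-free, $\varpi$-adically complete $\mathcal O$-module with
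$$L(X)/\varpi=\hat H^\epsilon(Z;M).$$
The group $C_G(Z)/Z$ acts $\mathcal O$-linearly on $L(X)$, compatibly with this identification.

**Lemma 6.1.** *Suppose $\epsilon=0$. Let $E=Z\times\langle g\rangle\cong C_p^2$, and suppose $g$ acts trivially on $L(X)$. If $\iota\in H^0(E;M)$ has nonzero image in $\hat H^0(Z;M)$, then $\alpha\iota\ne0$ for every nonzero $\alpha\in H^{>0}(E;\mathbb Z)$.*

*Proof.* Put $N=\hat H^0(Z;M)$. Consider the homotopy fixed point spectral sequences for $\langle g\rangle$ acting on $X^{tZ}$, $\mathbb Z^{tZ}$ and $M^{tZ}$.

The first is concentrated in even degrees, because $L(X)$ is torsion-free with trivial action. So it collapses. The second collapses because $\mathbb Z^{tZ}$ is an $H\mathbb Z$-module with trivial action. The third has
$$E_2=H^*(\langle g\rangle;\mathbb F_p)\otimes N[a^{\pm1}].$$
Its classes in $N$ come from the first, and they generate it as a module over the second. So it also collapses.

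The image of $\alpha$ in $\pi_*(\mathbb Z^{tZ})^{h\langle g\rangle}$ is nonzero. Indeed, $H^{>0}(E;\mathbb Z)$ embeds in $H^*(E;\mathbb F_p)$, which embeds in $\pi_*(\mathbb F_p^{tZ})^{h\langle g\rangle}$ by the Künneth formula. The leading term of $\iota$ is a nonzero element of $N$. So the product of the leading terms of $\alpha$ and $\iota$ is nonzero. ∎

**Lemma 6.2** (Minkowski's argument). *A finite group of $\mathcal O$-linear automorphisms of $L(X)$ that is trivial modulo $\varpi$ is an elementary abelian $p$-group.*

*Proof.* The map $g\mapsto(g-1)/\varpi\bmod\varpi$ is a homomorphism to an $\mathbb F_p$-vector space. Suppose its kernel contains an element $1+\varpi^kB$ of prime order $\ell$, with $k\ge2$ and $B\not\equiv0\bmod\varpi$. In the expansion of $(1+\varpi^kB)^\ell-1$, the term $\ell\varpi^kB$ has smaller valuation than all the others. This is a contradiction. ∎

**From now on, assume that every countable $\mathbb Z$-free $\mathbb ZG$-module has a lift.** A *plane* is a subgroup isomorphic to $C_p^2$.

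### 6.2. Centralizers of planes

**Lemma 6.3.** *For every plane $E$ there is a class $f\in H^*(G;\mathbb Z)$ of positive even degree with these properties.*

*(i) $f|_E\ne0$, and $f$ vanishes on every subgroup of order $p$.*

*(ii) If $M$ has a lift and $fH^{\rm odd}(G;M)=0$, then a power of $f$ annihilates $H^{\rm ev}(G;M)$.*

*Proof.* Consider the Atiyah–Hirzebruch spectral sequence for $KU^*(BG)$. By [At], the representation ring has dense image in $KU^0(BG)$. So each $E_\infty^{2m}$ is generated by $k$ elements, where $k$ is the number of conjugacy classes. For $m>0$ it therefore has order at most $|G|^k$.

Polynomials in the Chern classes of the regular representation are permanent cycles. The ring $R=H^{\rm ev}(E;\mathbb Z)/p$ is finite over their image. So the homogeneous parts of this image have unbounded order. Hence some such polynomial $f$ has $f|_E\ne0$ and is zero on some page $E_r$. The spectral sequence of a cyclic group collapses, which gives (i).

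For (ii), let $X$ lift $M$. Let $\mathcal B_i\subset\mathcal Z_i\subset H^*(G;M)$ be the boundaries and cycles defining page $i$ of the homotopy fixed point spectral sequence of $X[\beta^{-1}]$. Differentials change parity, and $f$ annihilates odd classes. Therefore
$$f\mathcal Z_i^{\rm ev}\subset\mathcal Z_{i+1}^{\rm ev},\qquad f\mathcal B_{i+1}^{\rm ev}\subset\mathcal B_i^{\rm ev},\qquad f\mathcal Z_r\subset\mathcal B_r.$$
Thus $f^{2r}H^{\rm ev}(G;M)=0$. ∎

**Proposition 6.4.** *The centralizer of every plane has elementary abelian Sylow $p$-subgroups.*

*Proof.* Let $E=Z\times\langle g\rangle$ be a plane, and take $f$ from Lemma 6.3. We first find a homomorphism $C_G(Z)\to C_p$ that does not kill $g$.

Put $M_0=\mathbb Z$. Given $M_i$, each $\alpha\in H^n(G;M_i)$ with $n$ odd determines an extension with submodule $M_i$, quotient $\mathbb Z\langle1-n-|f|\rangle$, and class $f\alpha$. Let $M_{i+1}$ be the amalgamated sum of all these extensions over $M_i$.

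The union $M$ of the $M_i$ is countable and $\mathbb Z$-free, and $fH^{\rm odd}(G;M)=0$. All cells have even degree, so $\hat H^{\rm odd}(Z;M_i)=0$.

The extension with class $f\alpha$ is the pullback of the one with class $\alpha$ along a map representing $f$. That map induces zero on $\hat H^0(Z;-)$. Hence
$$\hat H^0(Z;M_{i+1})\cong\hat H^0(Z;M_i)\oplus\textstyle\bigoplus\mathbb F_p$$
as $C_G(Z)$-modules. So $C_G(Z)$ acts trivially on $\hat H^0(Z;M)$, and the generator $\iota$ of $M_0$ is nonzero there.

Let $X$ lift $M$. By Lemma 6.3, a power of $f$ annihilates $\iota$. No power of $f|_E$ is zero. By Lemma 6.1, $g$ acts nontrivially on $L(X)$. Lemma 6.2 now gives the required homomorphism.

Let $A$ be a Sylow $p$-subgroup of the centralizer of a plane. Suppose its Frattini subgroup contains an element $g$ of order $p$. Choose a subgroup $Z\ne\langle g\rangle$ of order $p$ in that plane. Then $A\le C_G(Z)$, so every homomorphism $C_G(Z)\to C_p$ kills $g$. This is a contradiction. ∎

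**Lemma 6.5.** *There is a class $\zeta\in H^*(G;\mathbb Z)$ of odd degree that is nonzero on every plane.*

*Proof.* Fix a plane $E$ and a Sylow $p$-subgroup $A$ of $C_G(E)$. Put $W=N_G(E)/C_G(E)$. As $A$ is elementary abelian, $c$ extends to a class $c_A\in H^3(A;\mathbb Z)$.

Choose a nonempty product $u$ of classes in $H^2(A;\mathbb Z)$ that is nonzero on $E$ and zero on every other plane in $A$. Let $v$ be a multiple of $u$ in the polynomial ring on $H^2(A;\mathbb Z)$. Cyclic groups have no odd cohomology. So, by the double coset formula, $\operatorname{tr}_A^G(c_Av)$ vanishes on planes not conjugate to $E$. Its restriction to $E$ is
$$|C_G(E):A|\sum_{w\in W}w(c\cdot v|_E).$$

By linear independence of field automorphisms, $u|_E$ has a homogeneous multiple $v'$ with $t=\sum_wwv'\ne0$. Choose $v$ with $v|_E=q^{p-2}v't^{k-1}$. Since $cq^{p-2}$ is invariant, the restriction is a unit times $cq^{p-2}t^k$, which is nonzero.

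Choose $k$ for each conjugacy class of planes so that all degrees agree, and add the resulting classes. ∎

### 6.3. Odd Sylow subgroups

For $\zeta\in H^n(G;\mathbb Z)$ with $n$ odd, let
$$0\to\mathbb Z\to M_\zeta\to\mathbb Z\langle1-n\rangle\to0$$
be the extension with class $\zeta$. Let $\iota\in H^0(G;M_\zeta)$ be the image of $1$, so that $\zeta\iota=0$. On every cyclic subgroup, $M_\zeta$ is stably $\mathbb Z^2$.

Take $\zeta$ from Lemma 6.5, a lift $X$ of $M_\zeta$, and a subgroup $Z$ of order $p$. Then $L=L(X)$ is free of rank two over $\mathcal O$. It has two further properties.

**(A)** *If $Z\times\langle g\rangle$ is a plane, then $g$ does not act on $L$ as a scalar.*

The product map $L^{\otimes p}\to L(X^{\otimes p})$ is onto modulo $\varpi$, and hence onto. If $g$ were scalar on $L$, it would act trivially on $L(X^{\otimes p})$. This contradicts Lemma 6.1, since $\zeta\iota^{\otimes p}=0$.

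**(B)** *If $Z\le\langle t\rangle$, then $t$ acts trivially on $L$.*

By (1), $k^{\rm odd}_{\langle t\rangle}(X)=0$. So the composite
$$k^0_{\langle t\rangle}(X)\to\hat H^0(\langle t\rangle;M_\zeta)\to\hat H^0(Z;M_\zeta)$$
is onto. Thus $L$ is generated by elements fixed by $t$.

Let $p$ be odd, let $P$ be a noncyclic Sylow $p$-subgroup, and take $Z$ central in $P$. Over an algebraic closure, the two-dimensional representation of $P$ on $L$ is a sum of two characters. Their values have degree at most two over $\mathbb Q_p(\xi)$, so they are $p$th roots of unity. Let $\theta:P\to\mu_p$ be their ratio.

By (A), the only subgroup of order $p$ in $\ker\theta$ is $Z$. So $\ker\theta$ is cyclic. As $P$ is noncyclic and $p$ is odd, there is an element $g\in P\setminus Z$ of order $p$, and $\theta(g)\ne1$.

Suppose $t\in\ker\theta$ has order $p^2$. Then $\langle t,g\rangle$ has order $p^3$, so $(tg)^p=t^p$, which generates $Z$. By (B), $\theta(tg)=1$, a contradiction. Hence **$P\cong C_p\times C_p$**.

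### 6.4. Sylow $2$-subgroups

A noncyclic $2$-group of order at least $8$ contains a noncyclic subgroup of order $8$. We exclude all four possibilities.

**The group $C_2\times C_4$** is excluded by Proposition 6.4.

**The group $C_2^3$.** Take $Z$ in this subgroup. The subgroup acts on $L\otimes\mathbb Q$ by two sign characters. The kernel of their ratio contains an element outside $Z$, which contradicts (A).

**The group $Q_8$.** Let $\mathcal H$ be the ring of Hurwitz quaternions, with $Q_8$ acting by left multiplication. Put $M=\operatorname{Ind}_{Q_8}^G\mathcal H$, and let $Z$ be the centre of $Q_8$. Then $M|_Z$ is a sum of free modules and sign modules, so its Tate cohomology is odd.

If $X$ lifts $M$, then $L(X)/4$ lifts the $Q_8/Z$-module $\hat H^{-1}(Z;M)$ to a free $\mathbb Z/4$-module. The obstruction to such a lifting of a module $N$ lies in $H^2(Q_8/Z;\operatorname{End}N)$, and is block diagonal for direct sums. So the summand $\mathcal H/2\mathcal H$ also lifts to $\mathbb Z/4$.

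Let $\mathfrak P=(1+i)\mathcal H$, so that $\mathfrak P^2=2\mathcal H$. Each of $i-1$, $j-1$, $k-1$ maps $\mathcal H/\mathfrak P$ isomorphically onto $\mathfrak P/\mathfrak P^2$. So, in $2\times2$ blocks, $i$ and $j$ act on $\mathcal H/2\mathcal H$ as
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&\omega\\0&1\end{pmatrix},$$
with $\omega$ and $1+\omega$ invertible in $M_2(\mathbb F_2)$. Thus $\omega^2+\omega=1$ and $\operatorname{tr}\omega=1$.

Suppose these matrices lift to commuting involutions over $\mathbb Z/4$, with diagonal blocks $1+2A,\,1+2D$ and $1+2A',\,1+2D'$. Squaring shows that the lower left blocks vanish. The upper right blocks of the three relations then give, modulo $2$,
$$1+A+D=0,\qquad\omega+A'\omega+\omega D'=0,\qquad A\omega+D'=A'+\omega D.$$
Eliminating $D$ and $D'$ gives $[A'+\omega A,\omega]=1$. Multiplying by $\omega$ and taking traces gives $0=1$. So $M$ has no lift. The case $G=Q_8$ proves Corollary 1.

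**The group $H=D_8$.** We have
$$H^*(H;\mathbb F_2)=\mathbb F_2[x,y,e]/(xy),\qquad |x|=|y|=1,\quad|e|=2,\quad Sq^1e=(x+y)e.$$
The generator of $H^3(H;\mathbb Z)=\mathbb Z/2$ reduces to $(x+y)e$.

Let $\lambda$ be the sign character with $w_1(\lambda)=y$. Let $\phi\in H^3(H;\mathbb Z_\lambda)$ be the twisted Bockstein of $e+y^2$. It reduces to
$$\bar\phi=(Sq^1+y)(e+y^2)=xe+y^3.$$
Lift $\mathbb Z_\lambda$ to $ku\otimes S^{1-\lambda}$. Modulo $2$, its differential is $Sq^3$ on the Thom space of $\lambda$. On integral classes this agrees with the derivation $Q_1=Sq^1Sq^2+Sq^2Sq^1$. Since $Q_1e=(x+y)e^2+(x+y)^3e$, we get
$$\overline{d\phi}=Q_1\bar\phi+y^3\bar\phi=x^2e^2.$$

Let $0\to\mathbb Z\to N\to\Omega^2\mathbb Z_\lambda\to0$ have class $\phi$. Let $\iota\in H^0(H;N)$ be the image of $1$, so that $\phi\iota=0$. Suppose $\operatorname{Ind}_H^GN$ has a lift. Apply the Leibniz rule over $H$ and project to the summand $N$. This gives $\iota'\in H^3(H;N)$ with
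$$(d\phi)\iota=\phi\iota'.$$

The group $H^3(H;\Omega^2\mathbb Z_\lambda)=H^1(H;\mathbb Z_\lambda)$ has order two, and its generator reduces to $y$. The connecting map is injective on it, since $y\bar\phi=y^4\ne0$. Hence $\iota'\in H^3(H;\mathbb Z)\iota$.

The kernel of multiplication by $\iota$ on $H^6(H;\mathbb Z_\lambda)$ is $\phi H^3(H;\mathbb Z)$. Therefore $d\phi\in\phi H^3(H;\mathbb Z)$. The elements of this group reduce to $0$ and $x^2e^2+y^4e$. Neither equals $x^2e^2$, a contradiction.

So a Sylow $2$-subgroup is cyclic or $C_2\times C_2$.

### 6.5. The determinant

Let $E\cong C_p^2$ be a Sylow subgroup and $W=N_G(E)/C_G(E)$. Suppose that some $w\in W$ has $\det w\ne1$. Then $p$ is odd. We use the notation of §3.

Choose an eigenvector $v\in E\otimes\overline{\mathbb F}_p$ of $w$. Let $\mathfrak q=(f_0)\subset R$ be the prime generated by the forms vanishing at $v$. Put
$$f=q^{p-2}\prod_{w'\in W}w'f_0.$$
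The class $cf$ is $W$-invariant. Since the Sylow subgroup is abelian, $cf$ is the restriction of some $\zeta\in H^n(G;\mathbb Z)$, with $n\ge5$ odd.

Let $X$ lift $M=M_\zeta$, and put $\chi_\tau=\chi(X|_E\otimes\mathbf 1_\tau)$. We prove three incompatible statements:
$$\sum_\tau\chi_\tau=0,\qquad\chi_0\le p-1,\qquad\chi_\tau=-2\quad(\tau\ne0).\tag{7}$$

**The sum.** By Lemmas 4.3 and 3.3, a string stably isomorphic to $\hat U_p$ has a lift $Y$ in which every twist occurs once. So $\sum_\tau\chi_\tau=\chi(X\otimes Y)$. By (5),
$$\hat H^*(E;M\otimes\hat U_p)=\textstyle\bigoplus_i\hat H^*(Z_i;M),$$
which is generically zero. By Nakayama's lemma, $\chi(X\otimes Y)=0$.

**The upper bound.** Multiplication by $cf$ is generically injective on even classes. So $\hat H^{\rm ev}(E;M)$ has generic rank at most one. Thus $k_E^{\rm ev}(X)_{(0)}$ is cyclic, and has length at most $p-1$.

**The twisted terms.** Consider $d\iota\in\hat H^3(E;M)$. Its image on the top cell lies in $\hat H^{4-n}(E;\mathbb Z)$. This group is killed by powers of $a$ and of $b$, because $\hat H^{-1}(E;\mathbb Z)=0$. So, after localizing at $\mathfrak q$,
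$$d\iota=\alpha c\,\iota$$
for some $\alpha\in R_{\mathfrak q}$ of degree zero, unique modulo $f$.

The class $d\iota$ comes from $G$, so $w$ fixes it. Now $w$ fixes the line through $v$, and multiplies $c$ by a scalar other than $1$. Evaluating at $v$ gives $\alpha(v)=0$. So $\alpha\in\mathfrak qR_{\mathfrak q}$.

If $f_0$ divides $q$, put $u=q$ and $\tilde u=\tilde q$. Otherwise put $u=f_0$, and let $\tilde u\in\mathcal R$ be any lift. In both cases $u$ is a uniformizer of the graded discrete valuation ring $R_{\mathfrak q}$. By (2), $\beta^{p-1}\tilde u=0$ in $\mathcal R_{\mathfrak q}$.

Let $X/\tilde u$ be the cofibre of $\tilde u:\Sigma^{-|u|}X\to X$ over $E$, and put
$$B=\hat H^*(E;(X/\tilde u)/\beta)_{\mathfrak q}.$$
Since $u$ divides $f$ in $R_{\mathfrak q}$, the module $B$ is an extension of two even shifts of $(R_{\mathfrak q}/u)\{1,c\}$. So $B^{\rm ev}$ has length two, and $c:B^{\rm ev}\to B^{\rm odd}$ is bijective.

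The endomorphism $c^{-1}d$ of $B^{\rm ev}$ kills the image of $\iota$, which is nonzero. It therefore has at most one nonzero eigenvalue in $\mathbb F_p$. Hence $d+\tau:B^{\rm ev}\to B^{\rm odd}$ is bijective for all nonzero $\tau$, with at most one exception.

Take a nonzero $\tau$ for which it is bijective, and put $K=k_E^*(X\otimes\mathbf 1_\tau)_{\mathfrak q}$. By Lemma 3.1, $k_E^*((X/\tilde u)\otimes\mathbf 1_\tau)_{\mathfrak q}$ is odd, of length two. The long exact sequence for $\tilde u$ and Nakayama's lemma give $K^{\rm ev}=0$. They also show that $\tilde u$ is injective on $K$, with cokernel of length two.

It follows that $\beta^{p-1}K=0$. So $K$ has a finite filtration whose quotients are finitely generated $R_{\mathfrak q}$-modules. For each of these, $\operatorname{length}\operatorname{coker}u-\operatorname{length}\ker u$ equals the rank. Summing shows that $K$ has generic length two. Thus $\chi_\tau=-2$.

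Finally, $X$ is defined over $G$, so $\chi_\tau=\chi_{(\det w)\tau}$. As $\det w\ne1$, the possible exceptional twist also has $\chi_\tau=-2$.

This proves (7). But (7) gives $0\le(p-1)-2(p-1)$, which is false. So (d) holds, and the Theorem is proved. ∎

### 6.6. Proof of Corollary 3

If (d) fails, §6 gives a countable $\mathbb Z$-free module $M$ with no lift. Order $\mathbb Q\oplus M$ strictly by the first coordinate, with order unit $(1,0)$. This is a simple dimension group with a $G$-action. By [EHS] it is the invariant of a simple unital AF algebra.

If the action lifted to the algebra, $\mathbb Q\oplus M$ would have a lift $X$. The projection to $\mathbb Q$ lifts to a map $X\to ku\otimes\mathbb Q$, since $G$ has no higher cohomology with rational coefficients. The fibre of this map would be a lift of $M$. ∎
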